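# A projective surface with Kazhdan fundamental group and non-rigid local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corlette and Simpson showed that a non-rigid Zariski dense local system of rank two on a projective manifold comes from a curve. In any rank, a non-rigid local system produces holomorphic 1-forms on a ramified cover. We show that it need not produce any on an unramified cover. More strongly, we construct a smooth projective surface whose fundamental group has Kazhdan's property (T) and has a two-dimensional family of Zariski dense representations in $\mathrm{SL}_n(\mathbb C)$. The group is a central extension of a finite index subgroup of an elementary unitary group over $\mathbb Z[e^{\pi i/3}][x^{\pm1},y^{\pm1}]$.

## 1. Introduction

Let $S$ be a smooth complex projective variety. A semisimple representation $\pi_1(S)\to \mathrm{GL}_n(\mathbb C)$ is *rigid* if it is an isolated point of the character variety. A countable group has *property (T)* if each of its affine isometric actions on a real Hilbert space has a fixed point. This property passes to quotients and to subgroups of finite index, and it forces the abelianization to be finite.

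The basic sources of non-rigid representations are maps from finite étale covers of $S$ to curves and to abelian varieties. This leads to two questions.

1. If $\pi_1(S)$ has a non-rigid representation, does some finite étale cover of $S$ have a non-zero holomorphic 1-form?
2. Does $\pi_1(S)$ at least fail to have property (T)?

In this paper we answer both questions in the negative.

### 1.1. The explicit expression of the module $V$

Put $t=e^{\pi i/3}$ and $\mathcal O=\mathbb Z[t]$. Then $1-t=\bar t$ is a unit, and $\mathcal O^*=\mu_6$. Let $E=\mathbb C/\Lambda$ be an elliptic curve. Let
$$R=\mathcal O[\Lambda]\cong\mathcal O[x^{\pm1},y^{\pm1}],$$
with the involution $\overline{a\lambda}=\bar a\lambda^{-1}$.

Let $P\subset E$ be a set of $n$ points, where $6$ divides $n$, and let $\tilde P\subset\mathbb C$ be its preimage. Let $\mathcal F$ be the rank one $\mathcal O$-local system on $\mathbb C\setminus\tilde P$ with monodromy $t$ around each point. Since $t^n=1$, it descends to $E\setminus P$, and we fix a descent. Set
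$$V=H_1(\mathbb C\setminus\tilde P;\mathcal F),\qquad \langle v,w\rangle=\sum_{\lambda\in\Lambda}(v\cdot\lambda w)\,\lambda .$$
This is a free $R$-module of rank $n$ with a nonsingular skew-Hermitian form.

Let $M$ be a skew-Hermitian module over a ring $A$, with unitary group $U(M)$. A *hyperbolic pair* is a pair $(e,f)$ of isotropic vectors with $\langle f,e\rangle=1$. For such a pair, put
$$U_e=\{g\in U(M)\mid ge=e,\ g \text{ acts trivially on } e^\perp/Ae\}.$$
The *elementary unitary group* $EU(M)$ is the group generated by all the $U_e$. Each character $\chi\colon\Lambda\to\mathbb C^*$ gives a ring homomorphism $R\to\mathbb C$, hence a representation $EU(V)\to\mathrm{SL}_n(\mathbb C)$.

### 1.2. Main results

From now on, $n$ is a sufficiently large multiple of $6$.

**Theorem 1.1.** *There is a smooth complex projective surface $S$ such that $\pi_1(S)$ is a central extension of a finite index subgroup of $EU(V)$.*

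Let $\rho_\chi\colon\pi_1(S)\to\mathrm{SL}_n(\mathbb C)$ be the representation given by $\chi$.

**Theorem 1.2.** *The group $\pi_1(S)$ has property (T). Every $\rho_\chi$ is Zariski dense, and the map $\chi\mapsto[\rho_\chi]$ from $(\mathbb C^*)^2$ to the character variety has finite fibres.*

**Corollary 1.3.** *The representations $\rho_\chi$ are not rigid, but every finite étale cover of $S$ has first Betti number zero. For every prime $p$, the group $\pi_1(S)$ has an unbounded Zariski dense representation in $\mathrm{SL}_n$ of a finite extension of $\mathbb Q_p$.*

We do not compute the centre in Theorem 1.1, and we do not make the lower bound on $n$ explicit.

Both questions have positive answers in rank one. They also have positive answers for Zariski dense representations in $\mathrm{SL}_2(\mathbb C)$, by Corlette and Simpson [CS]. In higher rank, Zuo [Zuo] showed that a non-rigid Zariski dense representation in a simple group virtually factors through a variety of dimension at most the rank of the group. Simpson [Sim] used higher direct images to obtain non-rigid examples which do not factor through curves. Non-rigidity always gives 1-forms on a spectral cover, and hence symmetric differentials; see [BKT, Theorem 4.1], a result of Arapura and Klingler. By Corollary 1.3, the spectral cover cannot be replaced by an étale cover.

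Among abstract groups, $EL_3(\mathbb Z[x])$ has property (T) and non-rigid representations [Sh2], [EJ]. We know of no earlier Kähler group with both properties. At the opposite extreme, Hu and Wu [HW] have recently constructed infinite projective groups with no non-trivial linear representation.

Our local systems are those of the Riemann–Wirtinger integral [MW], and $\pi_1(S)$ is obtained from the braid group of $E$ by killing powers of twists. For the disc, such quotients go back to Coxeter [Cox] and Assion [Ass]. The powers that we kill occur in the Deligne–Mostow lattices [DM], as used by Dlugie [Dlu]. Projective realizations of quotients by powers of twists were studied by Aramayona and Funar [AF].

Several further ideas are borrowed. Subdiscs with trivial boundary monodromy were used by Venkataramana [Ven] to produce unipotent elements. Our centrality argument is modelled on the one for $K_2$ in [Mil, §5]. The proof of property (T) follows Shalom [Sh2], with the minimization argument of Mimura [Mim].

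The sections are arranged as follows. In Section 2 we define a quotient $G$ of a subgroup of the braid group of $E$. In Section 3 we give a presentation of $EU(V)$ and prove that it has property (T). In Section 4 we show that $G$ agrees with $EU(V)$ up to centre and finite index. In Section 5 we construct $S$ and prove the main results.

## 2. A quotient of the braid group of the torus

Here we collect standard facts on twisted homology (see [DM, §2]) and then define $G$.

### 2.1. Twisted homology of subsurfaces

Boundaries of subsurfaces always avoid $P$. A *$k$-disc* is a disc in $E$ containing $k$ points of $P$. An *arc* is an embedded path which joins two distinct points of $P$ and otherwise avoids $P$.

Since $1-t$ is a unit, twisted homology agrees with Borel–Moore homology at the punctures. So an arc has a class in $V$, once we choose an orientation, a lift to $\mathbb C$, and a generator of $\mathcal F$ along the lift. Other choices multiply the class by an element of $\mu_6\Lambda$. If three arcs bound a triangle containing no other point of $P$, their classes add up to zero when the choices are made on the triangle.

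Let $\Sigma$ be a connected subsurface with non-empty boundary which contains at least two points of $P$. Let $V_\Sigma$ be the twisted first homology of the preimage of $\Sigma\setminus P$. The surface $\Sigma$ retracts onto a *spine*, that is, a graph with vertex set $\Sigma\cap P$ whose edges are arcs. The module $V_\Sigma$ is free on these edges.

If $\Sigma$ lies in a disc, then $V_\Sigma=R\otimes_{\mathcal O}L_\Sigma$, where $L_\Sigma$ is the homology of one lift, and we put $M_\Sigma=L_\Sigma$. Otherwise we put $M_\Sigma=V_\Sigma$.

We call $\Sigma$ *admissible* if it is a $k$-disc with $k\equiv1 \pmod 6$, the complement of such a disc, or the annulus between two such discs. Its boundary circles have monodromy $t^{\pm1}$, so their twisted homology vanishes. By Mayer–Vietoris and Poincaré duality, cutting along such circles splits $V$ into an orthogonal sum of nonsingular modules. Cutting out a $1$-disc shows that $V$ is free of rank $n$.

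Let $Y$ be the module of a $7$-disc; it has rank $6$. A hole with monodromy $t$ has the same effect as a puncture, so the module of a $(6j+1)$-disc is $Y^j$. Hence, for admissible $\Sigma$,
$$M_\Sigma\cong M_0\oplus Y^j,\qquad \operatorname{rk}M_0\le7,\qquad j=\lfloor(|\Sigma\cap P|-1)/6\rfloor. \tag{2.1}$$
The module $V$ has the same form.

The boundary of a $6$-disc has trivial monodromy and defines an isotropic class $u$. In terms of a chain of five arcs in the disc, the coefficients of $u$ are, up to units, $1+t+\dots+t^{i-1}$ for $1\le i\le5$. The first and last are units. The class $u$ is orthogonal to arcs which do not cross the boundary, and it pairs to a unit with an arc which crosses it once.

Now take a $7$-disc with a chain through its points. The $6$-discs around the first six and the last six points give classes $u,u'$. After multiplication by a unit, these form a hyperbolic pair. In particular $Y$ contains a hyperbolic plane $H$.

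### 2.2. The group $G$

Let $B$ be the braid group of $E$ on the points $P$. Let $B^0$ be the kernel of the total displacement $B\to\Lambda$. It is generated by the half twists along arcs.

A braid is represented by a $\Lambda$-equivariant homeomorphism of $(\mathbb C,\tilde P)$, and this lifts to $\mathcal F$ uniquely up to $\mu_6$. A half twist has a preferred lift, which is the identity away from the preimage of its arc and commutes with $\Lambda$. We obtain a homomorphism
$$\bar\rho\colon B^0\longrightarrow U(V)/\mu_6 .$$

Let $\sigma$ denote a half twist, and $\tau_k$ the full twist of a $k$-disc $D$. The half twist acts as a complex reflection with eigenvalue $-t^{\pm1}$, which has order $3$. The twist $\tau_k$ acts on $V_D$ by $t^{\pm k}$ and fixes the classes outside $D$. These two submodules span a submodule of full rank if $t^k\neq1$. The twist $\tau_6$ is a transvection along $u$ and has infinite order.

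Hence $\bar\rho$ factors through
$$G=B^0\big/\big\langle\!\big\langle\,\sigma^3,\ \tau_7^6,\ \tau_8^3,\ \tau_9^2\,\big\rangle\!\big\rangle,$$
where the relations are imposed for all arcs and all discs.

Let $G(\Sigma)\subset G$ be the subgroup generated by the half twists in $\Sigma$. Let $G'(\Sigma)$ and $G'$ be the commutator subgroups of $G(\Sigma)$ and $G$. Suppose that $\Sigma$ is admissible and $V_\Sigma\ne V$. The preferred lifts of the half twists in $\Sigma$ act trivially on $V_\Sigma^\perp$. They therefore define a representation $\rho\colon G(\Sigma)\to U(M_\Sigma)$.

The braid group of a connected surface has the following *standard generators* [Bel]: the half twists along a chain through all the points, and the braids which move the last point along generators of the fundamental group of the surface. We use two consequences.

First, suppose that $\Sigma$ contains at least five points. Then any two arcs in $\Sigma$ are joined by a sequence of arcs in which consecutive terms are disjoint. Indeed, the braid group is transitive on arcs. Each standard generator either fixes the first arc of the chain or moves it to an arc disjoint from the fourth. Half twists along disjoint arcs are conjugate in the braid group of a disc, so
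$$G(\Sigma)=G'(\Sigma)\langle\sigma\rangle \tag{2.2}$$
for any half twist $\sigma$ in $\Sigma$. In particular $G'$ has index at most $3$ in $G$.

Second, let $D\subset D'$ be discs with $|D\cap P|<|D'\cap P|<n$. Then
$$G=\langle G(D'),\,G(E\setminus D)\rangle . \tag{2.3}$$
To see this, choose the chain so that it starts in $D$ and then runs through $D'$. The right side contains the half twists of the chain. It is normalized by the remaining standard generators, which we may take to be supported outside $D'$. So it contains all half twists.

## 3. Unitary groups

In this section $A$ is $\mathcal O$ or $R$. A *module* is a finitely generated projective $A$-module with a nonsingular skew-Hermitian form. It is free by [Swa].

Since $t+\bar t=1$, every module has a unique quadratic refinement. Moreover, $M\oplus(-M)\cong H^r$ if $M$ has rank $r$.

For a hyperbolic pair $(e,f)$, the map $g\mapsto gf-f$ is a surjective homomorphism $U_e\to e^\perp/Ae$. Its kernel is central in $U_e$ and consists of the maps
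$$v\longmapsto v+a\langle v,e\rangle e,\qquad a=\bar a .$$
The commutator of two elements with images $v,v'$ has $a=\pm(\langle v,v'\rangle+\overline{\langle v,v'\rangle})$. So if $e^\perp/Ae$ contains a hyperbolic pair, every element of the kernel is a single commutator.

### 3.1. A presentation of the elementary group

Let $W(M)$ be the semi-simplicial set whose $k$-simplices are the ordered $(k+1)$-tuples of mutually orthogonal hyperbolic pairs in $M$.

We use the following case of results of Friedrich [Fri, Theorem B and §3]. Her bounds depend only on the unitary stable rank, which is bounded in terms of the absolute stable rank [MKV], [MK]. The rings $\mathcal O$ and $R$ have absolute stable rank at most $4$, since their Krull dimension is at most $3$ [MKV].

**Theorem 3.1 (Friedrich).** *There is a constant $g_0$ with the following property. Let $M$ be a skew-Hermitian module over a commutative $\mathcal O$-algebra with involution of absolute stable rank at most $4$. If $M$ contains $H^{g_0}$, then $W(M)$ is simply connected, and $H_1(U(M))\to H_1(U(M\oplus H))$ is bijective.*

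Given orthogonal hyperbolic pairs spanning planes $H_1,H_2,\dots$, we write $M_i=(H_1\oplus\dots\oplus H_i)^\perp$. Let $w$ be the isometry exchanging the first two pairs, and $w'$ the one exchanging the second and third.

**Lemma 3.2.** *For each $r$ there is $j(r)$ such that the following hold for $M=M_0\oplus Y^j$ with $\operatorname{rk}M_0\le r$ and $j\ge j(r)$.*

1. *$EU(M)=\langle U_e,U_f\rangle$ for any hyperbolic pair $(e,f)$. This group is perfect and is the commutator subgroup of $U(M)$.*
2. *For $i\le3$, the group $EU(M)$ is transitive on the $(i-1)$-simplices of $W(M)$, with stabilizer $EU(M_i)$.*
3. *$EU(M)$ is generated by $EU(M_1)$ and $w$, subject to the relations*
$$w^2=(ww')^3=1,\qquad [w,EU(M_2)]=1 .$$

*Proof.* Suppose first only that $M\supset H^{g_0}$. For any pair orthogonal to $(e,f)$, the group $\langle U_e,U_f\rangle$ contains $\mathrm{Sp}_4(\mathbb Z)$ acting on the two planes. So it contains the exchange of the two pairs. As $W(M)$ is connected, this group is transitive on hyperbolic pairs, and hence equals $EU(M)$.

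By iteration, $EU(M)$ is transitive on embeddings of $H^k$ whenever $M\supset H^{k+g_0}$. We claim that it is then also transitive on embeddings of any module $N$ of rank $k$. Write $M=H^k\oplus M_k$, and let $N^\perp$ be the complement of an embedded copy of $N$. Then
$$N^\perp\oplus H^k\cong M\oplus(-N)\cong M_k\oplus(-N)\oplus H^k .$$
Transitivity allows us to cancel $H^k$, so $N^\perp$ contains $-N$. The embedding of $N$ therefore extends to $N\oplus(-N)\cong H^k$, and the claim follows.

Applying the claim repeatedly to $N=Y$ gives
$$U(M)=EU(M)\cdot U(N_0),\qquad N_0=M_0\oplus Y^{g_0+6}.$$
For large $j$, the complement of $N_0$ contains a second copy of $N_0$. By the claim, an element of $EU(M)$ carries the first copy to the second. Hence $U(M)/EU(M)$ is abelian.

The module $M_1$ is spanned by the vectors $gv-v$ with $g\in EU(M_1)$ and $v\in M_1$. So $U_e$ is generated by commutators in $EU(M)$. This proves (1).

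After increasing $j(r)$, assertion (1) also holds for $M_1,M_2,M_3$. Then (2) follows from the injectivity on $H_1$ in Theorem 3.1.

Assertion (3) is the usual presentation coming from an action on a simply connected complex [Bro]. In detail, let $\hat G$ be the group so presented. The cosets of $EU(M_1)$, $EU(M_2)$ and $EU(M_3)$ in $\hat G$ are the vertices, edges and triangles of a connected covering of the $2$-skeleton of $W(M)$. Its deck group is the kernel of $\hat G\to EU(M)$, which is therefore trivial. ∎

Elementary matrices act on the span of $e_1,\dots,e_k$, and dually on the span of $f_1,\dots,f_k$. This embeds $EL_k(A)$ in $EU(M)$. In particular, for $\lambda\in\Lambda$ and $A=R$, the group $EU(M)$ contains the element $d_\lambda$ which acts by $\lambda$ on $H_1$, by $\lambda^{-1}$ on $H_2$, and trivially on $M_2$.

### 3.2. Property (T)

**Proposition 3.3.** *The group $EU(V)$ is finitely generated and has property (T).*

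*Proof.* Fix a hyperbolic pair $(e,f)$ in $V$, with complement $V_1$.

*Step 1: $U_e$ and $U_f$ have fixed points in every affine isometric action of $EU(V)$.* The group $EL_3(R)$ has property (T) by [EJ]. Hence each of its conjugates has bounded orbits. If $v\in V_1$ belongs to a hyperbolic pair, some conjugate of $EL_3(R)$ contains a subgroup of $U_e$ which maps onto $Rv$.

Finitely many such vectors span $V_1$. Indeed, let $(e_2,f_2)$ be one pair in $V_1$. Its images under $U_{e_2}$ span $V_1$, and $V_1$ is finitely generated. The kernel of $U_e\to V_1$ consists of single commutators. So every element of $U_e$ is a product of boundedly many elements of finitely many conjugates of $EL_3(R)$.

Thus $U_e$ has bounded orbits, hence a fixed point, and the same holds for $U_f$. This also shows that $EU(V)$ is finitely generated.

*Step 2: the $1$-skeleton of $W(V)$ has finite diameter.* For a commutative ring, the condition of having absolute stable rank at most $4$ reads as follows [MKV]. For all $r_0,\dots,r_4$ there are $s_0,\dots,s_3$ such that, for all $h$, the row
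$$(r_0+s_0r_4,\ \dots,\ r_3+s_3r_4,\ 1+hr_4)$$
is unimodular. This condition passes to direct products. So $W(V^{\mathbb N})$, formed over the ring $R^{\mathbb N}$, is connected.

A sequence of vertices of $W(V)$ is a vertex of $W(V^{\mathbb N})$. A path from it to a constant sequence projects to paths of the same length in all factors. Hence distances in $W(V)$ are bounded. By Lemma 3.2(2), every element of $EU(V)$ is then a product of boundedly many elements of $EU(V_1)\cup\{w\}$.

*Step 3.* Choose a finite generating set in $U_e\cup U_f$, and suppose that property (T) fails. By [Sh1, Theorem 6.1], there is an affine isometric action in which every point is moved by at least $1$ by some generator.

Among all such actions, consider the infimum of the distance between the fixed sets of $U_e$ and $U_f$. Taking an ultraproduct, we find such an action in which this infimum is attained, by points $\xi$ and $\eta$.

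Let $g\in EU(V_1)$. It normalizes $U_e$ and $U_f$, so $(g\xi,g\eta)$ is another closest pair. By strict convexity, $g\xi-\xi=g\eta-\eta$. This vector is invariant under the linear parts of $U_e$ and of $U_f$, hence under that of $EU(V)$. So $g\mapsto g\xi-\xi$ is a homomorphism on $EU(V_1)$. It vanishes because this group is perfect.

By Step 2, the $EU(V)$-orbit of $\xi$ is bounded. So there is a fixed point, which is a contradiction. ∎

## 4. The structure of $G$

We first determine the image of $\rho$. We then study the braids obtained by pushing a $6$-disc around the other points. This will show that the kernel is central.

### 4.1. The image of $\rho$

**Lemma 4.1.** *If $\Sigma$ is admissible, contains sufficiently many points, and $V_\Sigma\neq V$, then $\rho(G'(\Sigma))=EU(M_\Sigma)$.*

*Proof.* Let $A$ be the ring of $M_\Sigma$. Choose two disjoint $7$-discs in $\Sigma$. Let $(u,u')$ be the hyperbolic pair of the first. Let $D_u$ and $D_v$ be $6$-discs in the first and the second, with boundary classes $u$ and $v$. By Lemma 3.2(1) and symmetry, it suffices to prove that $U_u\subset\rho(G(\Sigma))$.

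Let $I\subset u^\perp/Au$ be the image of $U_u\cap\rho(G(\Sigma))$. The kernel of $U_u\to u^\perp/Au$ consists of commutators, so it suffices to show that $I$ is everything. Take a spine which contains a chain in $D_u$ and has exactly one edge $\ell$ crossing $\partial D_u$. The other edges span $u^\perp$.

Let $h$ be an arc outside $D_u$. Push $D_u$ along a path to $h$, along a figure eight around the two ends of $h$, and back. This braid is supported in a disc, and the loop has trivial monodromy. So it fixes the classes of the arcs inside $D_u$, and it changes the classes of the arcs outside by multiples of $u$. Modulo $u$, it adds to $\ell$ the class of the loop, which is a unit times the class of $h$.

By varying the path, we get all multiples of $h$ by $\mu_6$ if $A=\mathcal O$, and by $\mu_6\Lambda$ if $A=R$. Hence $I\supset Ah$. In particular $I\supset Av$.

Now let $h$ be an arc inside $D_u$. The same construction for $D_v$ gives elements $g\in U_v\cap\rho(G(\Sigma))$ whose images run through the same multiples of $h$. These elements fix $u$, so they preserve $I$. Let $\ell'$ be an arc outside $D_u$ which crosses $\partial D_v$ once. Then $g\ell'-\ell'\in I$. Modulo $Av$, this is a fixed unit times the image of $g$. Hence $I\supset Ah$ in this case too. ∎

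### 4.2. A quotient of the fundamental group of the punctured plane

Let $P'$ be obtained from $P$ by deleting six points, and fix a base point $*\in E\setminus P'$. In this subsection, arcs have their ends in $P'$.

A *meridian* is a loop which follows a path from $*$ to a point of $P'$, goes once around it counterclockwise, and returns. By pushing $*$, the path can always be made embedded. The meridians generate the subgroup
$$\mathcal M=\pi_1(\mathbb C\setminus\tilde P',*)\subset\pi_1(E\setminus P',*).$$
A tuple of meridians is *standard* if the paths are embedded, are disjoint away from $*$, have distinct ends, and are ordered so that the product is a simple loop.

Let $\Pi$ be the quotient of $\mathcal M$ by the relations
$$m_1^6=1,\qquad m_1m_2m_1=m_2m_1m_2,\qquad (m_1m_2)^3=1,\qquad (m_1m_2m_3)^2=1 \tag{4.1}$$
for all standard tuples. Homeomorphisms of $(E,P',*)$ which preserve the orientation act on $\Pi$. Let $K$ be the kernel of the map $\Pi\to\mathbb Z/6$ sending each meridian to $1$.

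Put $V'=H_1(\mathbb C\setminus\tilde P';\mathcal F)$. The group $\mathcal M$ acts on an affine space over $V'$, each meridian acting by a map $v\mapsto tv+c$. Such maps satisfy (4.1). So taking the homology class defines a homomorphism $\varphi\colon K\to V'$, and
$$\varphi(mkm^{-1})=t\,\varphi(k)$$
for every meridian $m$.

**Lemma 4.2.** *Let $D$ be a disc containing $*$. The intersection of $K$ with the image of $\pi_1(D\setminus P')$ is abelian, and $\varphi$ maps it isomorphically onto $H_1(D\setminus P';\mathcal F)$.*

*Proof.* For two meridians, the first three relations in (4.1) define the triangle group of type $(2,3,6)$. This group is $\mathcal O\rtimes\mu_6$.

For a standard triple, write $m_1=m$, $m_2=ma_0$ and $m_3=mb_0$. Put $a_j=m^ja_0m^{-j}$ and $b_j=m^jb_0m^{-j}$, with indices modulo $6$. By the case of two meridians, the $a_j$ commute with one another and satisfy
$$a_{j+3}=a_j^{-1},\qquad a_ja_{j+2}a_{j+4}=1 .$$
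The same holds for the $b_j$.

We have $m_1m_2m_3=m^3a_{-1}b_0$. Its square is $a_{-1}^{-1}b_0^{-1}a_{-1}b_0$. Hence $a_j$ commutes with $b_{j+1}$ for all $j$.

Next, $m_2m_3=m^2a_{-1}b_0$. Its cube is $a_1b_2\,a_3b_4\,a_5b_0$. Therefore
$$a_1b_2a_3b_4=(a_5b_0)^{-1}=a_5^{-1}b_0^{-1}=a_1a_3b_2b_4 .$$
Hence $a_j$ also commutes with $b_{j-1}$. The elements $b_{j-1}$ and $b_{j+1}$ generate all the $b_i$, so every $a_j$ commutes with every $b_i$.

If $D$ contains $k$ points, apply this to the triples $(m_1,m_i,m_j)$ of a standard generating tuple. The group in question is then an $\mathcal O$-module with $k-1$ generators. It maps onto a free module of rank $k-1$, so the map is an isomorphism. ∎

A *tether* of an arc $f$ is an embedded path $\gamma$ from $*$ to $f$ which avoids $P'$ and meets $f$ only at its end. Let $T(f,\gamma)\cong\mathcal O$ be the group given by Lemma 4.2 for a thin disc around $\gamma\cup f$.

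**Lemma 4.3.**

1. *The group $T(f,\gamma)$ does not change under an isotopy of $\gamma$ in $E\setminus f$ which is allowed to cross points of $P'$.*
2. *A meridian whose loop avoids $f$ normalizes $T(f,\gamma)$, and acts on it by $t$.*
3. *If $f\cap f'=\emptyset$, then $T(f,\gamma)$ and $T(f',\gamma')$ commute, for all tethers $\gamma,\gamma'$.*

*Proof.* (1) Crossing one point conjugates $T(f,\gamma)$ by a meridian or its inverse. This takes place in a disc with three points, so Lemma 4.2 applies.

(2) Conjugation by the meridian is induced by pushing $*$ along it. The loop is null-homotopic in $E\setminus f$, so the new tether is isotopic to $\gamma$ in the sense of (1). The action is by $t$ because $\varphi$ is injective on $T(f,\gamma)$.

(3) By (1), we may move $\gamma'$ off $f$. Then each element of $T(f',\gamma')$ is a word of total exponent $0$ in meridians avoiding $f$. Now apply (2). ∎

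**Lemma 4.4.** *Let $f,f'$ be arcs which meet only at one common end $p$. Let $C(f,f')$ be the group generated by the commutators $[k,k']$ with $k\in T(f,\gamma)$ and $k'\in T(f',\gamma')$, for all tethers $\gamma,\gamma'$. Then $C(f,f')$ is central in $\Pi$.*

*Proof.* *Sliding.* Let $h$ be an arc which starts at the free end of $f$ and is otherwise disjoint from $f\cup f'$. Let $f_2$ be the third side of a thin triangle along $f\cup h$.

By Lemma 4.3(1), we may assume that $\gamma$ avoids $h$. By Lemma 4.2, we can write $k=k_2l$, where $k_2$ and $l$ lie in groups $T(f_2,\cdot)$ and $T(h,\cdot)$, and these three elements commute. The element $l$ commutes with $k'$ by Lemma 4.3(3). Hence
$$[k,k']=[k_2,k'] .$$
In particular $C(f,f')=C(f_2,f')$. We can slide the free end of $f'$ in the same way.

*Rotation.* Choose a disc containing $f\cup f'$ and exactly one further point. Arrange the three points other than $p$ on a triangle around $p$. We may assume that $\gamma$ and $\gamma'$ each enter this disc only once.

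Slide $f$ and $f'$ alternately to the unoccupied vertex, always in the same direction. After six slides, each arc has made one full turn around $p$. By the triangle relation of Section 2.1, the class in $V'$ follows the continuation of the chosen generator of $\mathcal F$. So both classes have been multiplied by $t$, or both by $t^{-1}$. By Lemma 4.2, this gives
$$[tk,tk']=[k,k'] .$$
By Lemma 4.3(2), any meridian $m_0$ which avoids $f\cup f'$ therefore centralizes $C(f,f')$.

*Invariance.* Consider the braid group of the points $P'\setminus\{p\}$ in $E\setminus\{*,p\}$. Let $q,q'$ be the free ends of $f,f'$. Choose a chain beginning with $q,r,q'$, such that the quadrilateral $p,q,r,q'$ bounds a disc containing no other point of $P'$ and not containing $*$.

The fundamental group of $E\setminus\{*,p\}$ is generated by two loops around the torus and one loop around $*$. So we can choose standard generators each of which is either supported away from $f\cup f'$ or a half twist along an arc suitable for sliding. All of them preserve $C(f,f')$.

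This braid group is transitive on the meridians of points other than $p$. So all these meridians centralize $C(f,f')$.

Finally, let $m$ be a meridian of $p$. Choose a meridian $m'$ of another point which forms a standard pair with $m$. The braid relation gives
$$m=m'\,(mm'm^{-1})\,m'^{-1}.$$
The right side is a word in meridians of that other point. So $m$ also centralizes $C(f,f')$. ∎

**Proposition 4.5.** *The group $[K,K]$ is central in $\Pi$. If an orientation preserving homeomorphism of $(E,P',*)$ fixes a meridian and acts trivially on $V'$, then it acts trivially on $\Pi$.*

*Proof.* The groups $T(f,\gamma)$ generate a normal subgroup of $\Pi$. Modulo this subgroup, the two meridians in any standard pair are equal. Any two meridians are joined by a sequence of such pairs, by the argument with standard generators in Section 2.2. Hence the $T(f,\gamma)$ generate $K$.

Let $C$ be the central subgroup generated by all the groups $C(f,f')$. Fix $f$ and $\gamma$. By van Kampen's theorem in the plane, $\mathcal M$ is generated by meridians of two kinds: those which avoid $f$, and those of the ends of $f$ whose paths avoid $f$ until the end.

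A meridian of the second kind is the product of one of the first kind and an element of some $T(f',\gamma')$, where $f'$ meets $f$ only at that end. So, modulo $C$, every one of these generators acts on $T(f,\gamma)$ by $t$. Hence $K$ centralizes $T(f,\gamma)$ modulo $C$, and $[K,K]\subset C$.

It also follows that $K/[K,K]$ is an $\mathcal O$-module. It is therefore a quotient of $H_1(\mathcal K)\otimes_{\mathbb Z[\mathbb Z/6]}\mathcal O$, where $\mathcal K=\ker(\mathcal M\to\mathbb Z/6)$. This last module equals $V'$, because $H_*(\mathbb Z/6;\mathcal O)=0$.

Now let $\beta$ be a homeomorphism as in the statement, fixing the meridian $m_0$. It acts trivially on $K/[K,K]$. So $\beta(k)=k\,\psi(k)$ for a homomorphism $\psi\colon K/[K,K]\to[K,K]$. Conjugating by $m_0$ gives $\psi(tv)=\psi(v)$. Since $1-t$ is a unit, $\psi$ is trivial. As $\Pi=\langle K,m_0\rangle$, the result follows. ∎

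### 4.3. Centrality of the kernel

**Proposition 4.6.** *Let $N$ be a $7$-disc and $\Sigma=E\setminus N$. The kernel of $\rho\colon G(\Sigma)\to U(V_\Sigma)$ is central in $G$.*

*Proof.* Number the points along a chain so that $N$ contains the first seven. Let $\sigma_1,\sigma_2,\dots$ be the half twists of the chain. Let $D_u\subset N$ be the disc around the first six points, and let $P'$ consist of the other points. Take $*\in D_u$.

Pushing $D_u$ along loops maps $\mathcal M$ to $G$. The image commutes with the twist $\tau_6$ of $D_u$. Pushing $D_u$ once around one, two or three points gives, up to inversion,
$$\tau_7\tau_6^{-1},\qquad \tau_8\tau_6^{-1}\sigma^{-2},\qquad \tau_9\tau_6^{-1}\tau_3^{-1}.$$
In each product the factors commute.

We have $\sigma^3=1$, and also $\tau_3^2=1$, since the three-strand braid group modulo $\sigma^3$ is $\mathrm{SL}_2(\mathbb F_3)$. So the three power relations in (4.1) hold modulo $\langle\tau_6\rangle$. The braid relation in (4.1) holds as well: it says that the cube of the half twist on the two points acts trivially by conjugation. Hence, modulo $\langle\tau_6\rangle$, the push map factors through $\Pi$.

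Let $\beta\in G(\Sigma)$ satisfy $\rho(\beta)=1$. It fixes the meridian of the seventh point inside $N$. The inclusion $\Sigma\setminus P\subset E\setminus P'$ is a homotopy equivalence, so $V'=V_\Sigma$, and $\beta$ acts trivially on $V'$.

By Proposition 4.5, the commutator of $\beta$ with any push lies in $\langle\tau_6\rangle$. This commutator is also in the kernel of $\bar\rho$, and $\bar\rho(\tau_6)$ has infinite order. So $\beta$ commutes with all pushes. It also commutes with $\sigma_1,\dots,\sigma_6$, whose supports lie in $N$.

Let $m$ be the push of $D_u$ around the eighth point. Up to inversion,
$$m=x_1\cdots x_6,\qquad x_i=(\sigma_7\cdots\sigma_{i+1})\,\sigma_i^2\,(\sigma_7\cdots\sigma_{i+1})^{-1}.$$
The element $\sigma_6$ commutes with $x_1,\dots,x_5$, and $x_6=\sigma_6^{-1}\sigma_7^2\sigma_6$. Using $\sigma_7^3=1$, we get
$$m^{-1}\sigma_6m\sigma_6^{-1}=x_6^{-1}\sigma_7^2=\sigma_6^{-1}\sigma_7\sigma_6\sigma_7^{-1}=\sigma_6\sigma_7\sigma_6 .$$
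Hence $\beta$ commutes with $\sigma_7$.

The centralizer of the kernel is invariant under conjugation by the braid group of $\Sigma$. It contains $\sigma_7$ and $\sigma_8\sigma_7\sigma_8^{-1}=\sigma_7^{-1}\sigma_8\sigma_7$. So it contains $\sigma_8$, and therefore all of $G(\Sigma)$. By (2.3), it is the whole group $G$. ∎

Let $Z\subset G'$ be the subgroup generated by the kernels of $\rho$ on the groups $G'(E\setminus N)$, for all $7$-discs $N$. By Proposition 4.6, it is central in $G$.

**Theorem 4.7.** *There is a surjective homomorphism $s\colon EU(V)\to G'/Z$ such that $\bar\rho\circ s$ is the natural map $EU(V)\to U(V)/\mu_6$.*

*Proof.* Choose discs $N\subset D\subset D'$ with $7$, $6j+1$ and $12j+1$ points. We take $j$ large and $n$ much larger. By (2.1), Lemmas 3.2 and 4.1 then apply to all the modules below.

Each of the surfaces $D$, $D'$, $D'\setminus N$, $E\setminus D$ and $E\setminus N$ lies in the complement of a $7$-disc. For each such surface $\Sigma$, the image of $G'(\Sigma)$ in $G'/Z$ is therefore isomorphic to $EU(M_\Sigma)$ via $\rho$. Denote the inverse isomorphism by
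$$\iota_\Sigma\colon EU(M_\Sigma)\longrightarrow G'/Z .$$
These maps are compatible with inclusions of surfaces.

We have $L_D=L_N\oplus Y^{j-1}$, and $Y^8\supset H^8\supset(-L_N)\oplus H^2$. So there are orthogonal hyperbolic planes $H_1,\dots,H_8$ in $L_N\oplus Y^8$ with
$$L_N\subset H_1\oplus\dots\oplus H_6 .$$
Let $V_i$ and $L_i$ be the orthogonal complements of $H_1\oplus\dots\oplus H_i$ in $V$ and in $L_{D'}$, respectively.

We first note that
$$EU(V_i)=\langle EU(L_i),\ EU(V_{E\setminus D})\rangle . \tag{4.2}$$
To see this, take a hyperbolic pair $(e,f)$ in $L_{D'\setminus D}$. In the quotient $e^\perp/Re$ of $U_e$, the two groups on the right give the classes of the vectors in $L_i$ and in $V_{E\setminus D}$. Conjugation by the elements $d_\lambda\in EU(V_{E\setminus D})$ gives all their $\Lambda$-multiples. So the right side contains $U_e$, and likewise $U_f$. This proves (4.2).

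By descending induction on $i\le6$, we construct homomorphisms
$$s_i\colon EU(V_i)\longrightarrow G'/Z$$
which agree with $\iota_{D'}$ on $EU(L_i)$ and with $\iota_{E\setminus D}$ on $EU(V_{E\setminus D})$.

For $i=6$ we have $V_6\subset V_{E\setminus N}$, and we let $s_6$ be the restriction of $\iota_{E\setminus N}$. Since $L_6\subset L_{D'\setminus N}$, both compatibilities hold.

Suppose that $s_i$ is defined. Let $w$ exchange $H_i$ and $H_{i+1}$, and let $w'$ exchange $H_{i+1}$ and $H_{i+2}$. Put $\tilde w=\iota_D(w)$. We check the relations of Lemma 3.2(3) for $V_{i-1}$.

The relations $\tilde w^2=(\tilde w\,s_i(w'))^3=1$ hold because they hold in $EU(L_{D'})$. For the same reason, $\tilde w$ commutes with $s_i(EU(L_{i+1}))$. It commutes with $s_i(EU(V_{E\setminus D}))$ because the supports are disjoint. By (4.2), it commutes with $s_i(EU(V_{i+1}))$.

Hence $s_i$ extends to $s_{i-1}$, with $s_{i-1}(w)=\tilde w$. This extension agrees with $\iota_{D'}$ on $EU(L_{i-1})$, since that group is generated by $EU(L_i)$ and $w$.

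Put $s=s_0$. Its image contains the images of $G'(D')$ and $G'(E\setminus D)$. These two groups generate $G'$, by (2.3) and by (2.2) applied to a half twist in $D'\setminus D$. So $s$ is surjective. The assertion on $\bar\rho\circ s$ holds on the generators in (4.2). ∎

**Corollary 4.8.** *The group $G$ has property (T).*

*Proof.* By Proposition 3.3 and Theorem 4.7, the group $G/Z$ has property (T). The subgroup $Z$ is central, and $G$ has finite abelianization. So $G$ has property (T) by Serre's theorem [BHV, Theorem 1.7.11]. ∎

## 5. The projective surface

In this section we pass from $G$ to a projective surface. We blow up three points to make the twists $\tau_7,\tau_8,\tau_9$ into meridians. We then take a general surface, which avoids the locus where the local monodromy is infinite.

### 5.1. Construction of $S$

The effective divisors on $E$ linearly equivalent to $P$ form a projective space $\mathbb P^{n-1}$. Let $\Omega\subset\mathbb P^{n-1}$ be the open set of reduced divisors. It is a fibre of the sum map from the configuration space to $E$. This map is a fibre bundle and $E$ is aspherical, so $\pi_1(\Omega)=B^0$.

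For $k=7,8,9$, choose a divisor $b_k\in\mathbb P^{n-1}$ with one point of multiplicity $k$ and $n-k$ simple points. As local coordinates at $b_k$, use the elementary symmetric functions $e_1,\dots,e_k$ of the $k$ nearby points and the positions of all but one of the others. Give $e_i$ weight $i$ and the other coordinates weight $1$.

Let $\mathbb P'\to\mathbb P^{n-1}$ be the weighted blow-up of the three points. It is the blow-up of an ideal of finite colength, so $\mathbb P'$ is projective.

A meridian of the exceptional divisor over $b_k$ rescales $k$ distinct points by $e^{2\pi i\theta}$, $0\le\theta\le1$. So it is a twist $\tau_k$. A meridian of the discriminant is a half twist $\sigma$.

Let $\Delta\subset\mathbb P'$ be the strict transform of the locus of divisors having a point of multiplicity at least $6$. It has codimension $5$.

**Lemma 5.1.** *Let $c$ be a holomorphic map from a disc to $\mathbb P'$, with $c(0)\notin\Delta$ and $c(z)\in\Omega$ for $z\neq0$. Then a small loop around $0$ has finite order under $\bar\rho$.*

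*Proof.* The braid group on at most five strands modulo $\sigma^3$ is finite [Cox]. If $c(0)$ is not on an exceptional divisor, the loop is supported in disjoint discs with at most five points each. So it has finite order.

Suppose that $c(0)$ lies over $b_k$. After a ramified base change, the $k$ colliding points are $z^a p_i(z)$, where $a>0$ and the $p_i$ are holomorphic. Since $c(0)\notin\Delta$, no six of the $p_i(0)$ are equal.

Thus a power of the loop is the product of $\tau_k^a$ and a braid of the previous kind. The two factors commute, and both have finite order. ∎

By Selberg's lemma, $EU(V)$ has a torsion-free normal subgroup $\Gamma$ of finite index. It embeds in $U(V)/\mu_6$, so $s$ is injective on it. Let $\pi\subset G'$ be the preimage of $s(\Gamma)$. Then $\pi$ has finite index in $G$ and is a central extension of $\Gamma$ by $Z$. Let $\tilde\pi\subset B^0$ be the preimage of $\pi$.

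Let $S_0\subset\mathbb P'$ be a general surface cut out by very ample divisors. It avoids $\Delta$. It meets the discriminant and the three exceptional divisors transversally at general points. By the Lefschetz theorem for quasi-projective varieties [GM, Part II, §5.1],
$$\pi_1(S_0\cap\Omega)\cong\pi_1(\Omega)=B^0 .$$

Let $S^\circ\to S_0\cap\Omega$ be the finite étale cover with fundamental group $\tilde\pi$. Let $S$ be a smooth projective compactification of $S^\circ$ which maps to $S_0$ and whose boundary is a divisor.

### 5.2. Proofs of the main results

*Proof of Theorem 1.1.* The map $\tilde\pi\to\pi_1(S)$ is surjective. Its kernel is normally generated by the meridians of the boundary curves. By Lemma 5.1, these have finite order in $\Gamma$, so they are trivial there. Hence $\tilde\pi\to\Gamma$ factors through $\pi_1(S)$.

Each relator of $G$ commutes with the braids that move a point outside its support around the torus. So all relators of a given type are already conjugate in $B^0$. Therefore the kernel of $\tilde\pi\to\pi$ is generated by conjugates of powers of the four meridians described above.

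Each such element is, up to conjugation, the boundary loop of a punctured disc in $S^\circ$ whose image in $S_0$ extends across the puncture. By properness, the map to $S$ also extends. So the element is trivial in $\pi_1(S)$.

We thus have surjections
$$\pi\longrightarrow\pi_1(S)\longrightarrow\Gamma .$$
Their composite has the central kernel $Z$. Hence $\pi_1(S)$ is a central extension of $\Gamma$. ∎

*Proof of Theorem 1.2.* The group $\pi_1(S)$ is a quotient of the finite index subgroup $\pi$ of $G$. So it has property (T) by Corollary 4.8.

Fix $\chi$. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the image of $EU(V)$. It is also the Lie algebra of the closure of the image of $\Gamma$. For $v\in V$, we write $v$ and $v^*$ for the specializations of $v$ and $\langle\cdot,v\rangle$.

Let $(e,f)$ be a hyperbolic pair. The logarithms of the elements of $U_e$ show that $\mathfrak g$ contains $e\otimes e^*$. They also show that it contains
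$$a\,v\otimes e^*+\bar a\,e\otimes v^*\qquad(a\in\mathcal O,\ v\perp e,f).$$
Taking $a=1$ and $a=t$, we find that $v\otimes e^*$ and $e\otimes v^*$ lie in $\mathfrak g$. The same holds with $f$ in place of $e$. These elements generate $\mathfrak{sl}_n$, so $\rho_\chi$ is Zariski dense.

Choose $k>0$ such that $d_x^k$ and $d_y^k$ lie in $\Gamma$. For $\lambda=x,y$, we have
$$\operatorname{tr}\rho_\chi(d_\lambda^k)=2\chi(\lambda)^k+2\chi(\lambda)^{-k}+n-4 . \tag{5.1}$$
So the character of $\rho_\chi$ determines $\chi$ up to finitely many choices. ∎

*Proof of Corollary 1.3.* The first assertion follows from Theorem 1.2, since a finite index subgroup of a group with property (T) has finite abelianization. For the second, take $\chi(x)=p$ and $\chi(y)=1$. Then $\rho_\chi$ is defined over $\mathbb Q(t)$. For large $k$, the trace (5.1) with $\lambda=x$ is not $p$-integral. Hence $\rho_\chi$ is unbounded at every place above $p$. ∎
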